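\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bC{\mathbb C}
\def\bD{\mathbb D}
\def\bN{\mathbb N}
\def\bR{\mathbb R}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\fn{\mathfrak n}
\def\fv{\mathfrak v}
\def\fz{\mathfrak z}
\def\al{\alpha}
\def\la{\lambda}
\def\ph{\varphi}
\def\eps{\varepsilon}
\def\lan{\langle}
\def\ran{\rangle}
\def\tr{\operatorname{tr}}
\def\Pf{\operatorname{Pf}}

\begin{document}

\title[Local solvability on nilpotent groups]
{Local solvability on nilpotent Lie groups\\ and nilpotent Gelfand pairs:\\ a necessary and sufficient condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 22E30, 35A01; Secondary: 22E25, 43A80, 43A90}
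\keywords{Local solvability, Nilpotent Lie groups, Plancherel measure, Gelfand pairs}

\begin{abstract}
Hypoellipticity of a homogeneous left-invariant differential operator $D$ on a graded group $N$ is characterised by the Rockland condition on the irreducible representations of $N$. We characterise local solvability in terms of the same representations. If $\sigma(\pi)$ is the least singular value of $\pi(D^*)$ on a finite-dimensional space of low-frequency vectors, then $D$ is locally solvable if and only if some negative power of $\sigma$ is integrable for the Plancherel measure. Nothing is assumed on the step of $N$, or on the order and the symbol of $D$.

For the invariant operators of a nilpotent Gelfand pair, homogeneity can be dropped: such an operator is locally solvable if and only if some negative power of its Gelfand transform is locally integrable on the spectrum.
\end{abstract}

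\maketitle
\tableofcontents

\section{Introduction}

Let $\bD(N)$ be the algebra of left-invariant differential operators, with complex coefficients, on a connected and simply connected nilpotent Lie group $N$. A compact group $K$ of automorphisms forms with $N$ a {\it nilpotent Gelfand pair} if the subalgebra $\bD(N)^K$ is commutative. A system $\cD=(D_1,\dots,D_d)$ of symmetric generators then realises the Gelfand spectrum as a closed set $\Sigma_\cD\subset\bR^d$ \cite{FeRu}, and the Gelfand transform turns $P(D_1,\dots,D_d)$ into multiplication by the polynomial $P$. Fischer, Ricci and Yakimova \cite{FRY1,FRY2}, continuing \cite{ADR,FiRi}, have shown for large classes of pairs that this transform acts on Schwartz functions just as the Euclidean Fourier transform does.

This paper is about the other basic use of the Fourier transform, the solution of equations. An operator $D\in\bD(N)$ is {\it locally solvable} if the identity has a neighbourhood $U$ such that $Du=g$ has a distribution solution on $U$ for each $g\in C^\infty_c(U)$. On $\bR^n$ this holds for all $D\ne0$, whereas Lewy's operator on the Heisenberg group is not locally solvable. We want to read solvability from the values of $P$ on $\Sigma_\cD$ and, when no group $K$ is present, from the operators $\pi(D)$, $\pi\in\widehat N$.

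The model for such a statement is Rockland's criterion \cite{Ro}, proved in general by Helffer and Nourrigat \cite{HN}: a homogeneous operator on a graded group is hypoelliptic if and only if it is injective on the smooth vectors of each nontrivial $\pi\in\widehat N$. Such operators are called {\it Rockland operators}. A counterpart for solvability has been sought since the same years, with the following main results.
\begin{enumerate}
\item[(i)] Nonzero bi-invariant operators are locally solvable \cite{Ra}. So is $D$ if $\pi(D)$ has, for generic $\pi$, a bounded right inverse whose norm is suitably controlled \cite{Rt,Co1}.
\item[(ii)] A homogeneous $D$ is not locally solvable if $\pi(D^*)$ has null vectors which vary smoothly over an open set of generic representations \cite{CR}; here $D^*$ is the formal adjoint. In \cite{Mu} exact null functions are replaced by approximate ones in the Schwartz class.
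\item[(iii)] Necessary and sufficient conditions are known for transversally elliptic operators on certain two-step groups \cite{CR}, and for second-order operators with real principal part on two-step groups \cite{MR1,MR2}. General homogeneous operators on the Heisenberg group, where dilations leave only two generic representations, are studied in \cite{Co2,MPR}, and we claim no novelty for that case.
\end{enumerate}

To our knowledge, no condition on representations has been shown to be both necessary and sufficient on general graded groups, or on general two-step groups. Generic injectivity of $\pi(D^*)$ is not enough, as the Diophantine conditions of M\"uller and Ricci \cite{MR1} show, so the answer has to be quantitative.

We measure frequencies with an auxiliary operator $L$, which is either a positive Rockland operator, if $N$ is graded, or the Laplacian $-\sum X_j^2$ of a basis of the Lie algebra $\fn$. For $\pi\in\widehat N$ and $\la>0$, let $\cH_\pi(\la)$ be the spectral subspace of $\pi(L)$ relative to $[0,\la]$. It has finite dimension, and we set
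$$
\sigma_D(\pi,\la)=\min\big\{\|\pi(D^*)v\|:v\in\cH_\pi(\la)\,,\ \|v\|=1\big\}\ ,
$$
with the value $+\infty$ if $\cH_\pi(\la)=\{0\}$. Thus $\sigma_D(\pi,\la)$ is the least singular value of a finite matrix. Let $\mu$ denote the Plancherel measure on $\widehat N$.

\begin{theorem}\label{main}
Let $N$ be graded, $L$ a positive Rockland operator, and $D\in\bD(N)$ homogeneous. Then $D$ is locally solvable if and only if
\begin{equation}\label{criterion}
\int_{\widehat N}\sigma_D(\pi,1)^{-\kappa}\,d\mu(\pi)<\infty\qquad\text{for some }\kappa>0\ .
\end{equation}
\end{theorem}

Notice that $\sigma_D$ is computed in one representation at a time. No derivatives with respect to $\pi$ occur, and any null set of representations, in particular the singular ones, can be ignored.

Theorem \ref{main} follows from a statement which requires no dilations. Let $B_r$ be the ball of radius $r$ about the identity $0$, for a left-invariant Riemannian metric, and let $\|f\|_{C^s}$ be the largest sup-norm of the left-invariant derivatives $X^\al f$, $|\al|\le s$. We call $D$ {\it polynomially solvable} if there are $C,s$ such that, for every $r\ge1$, some distribution $E_r$ satisfies
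$$
DE_r=\delta_0\ \text{ on }B_r\ ,\qquad |\lan E_r,f\ran|\le Cr^s\|f\|_{C^s}\quad\forall\,f\in C^\infty_c(N)\ .
$$
In this case $Du=g$ can be solved on any bounded open set, for any distribution $g$ on $N$.

\begin{theorem}\label{general}
An arbitrary $D\in\bD(N)$, on an arbitrary $N$, is polynomially solvable if and only if there are $C,A,\kappa>0$ such that
\begin{equation}\label{sublevel}
\mu\big\{\pi:\sigma_D(\pi,\la)\le\eps\big\}\le C\la^A\eps^\kappa\ ,\qquad\forall\,\la\ge1\,,\ \eps>0\ .
\end{equation}
\end{theorem}

We do not claim that \eqref{sublevel} is necessary for the local solvability of general non-homogeneous operators. It is necessary, however, for the invariant operators of a Gelfand pair. Let $\beta$ be the Plancherel measure on $\Sigma_\cD$.

\begin{theorem}\label{gelfand}
Let $(N,K)$ be any nilpotent Gelfand pair and $D=P(D_1,\dots,D_d)$. The following are equivalent:
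\begin{enumerate}
\item[(i)] $D$ is locally solvable;
\item[(ii)] $D$ is polynomially solvable;
\item[(iii)] $|P|^{-\kappa}\in L^1_{\rm loc}(\Sigma_\cD,\beta)$ for some $\kappa>0$.
\end{enumerate}
They hold as soon as one homogeneous component of $D$ is locally solvable.
\end{theorem}

The last assertion contains Stein's observation \cite{St} that the unsolvable Kohn Laplacian on the Heisenberg group becomes solvable when a nonzero constant is added. For other non-homogeneous operators on that group, cf. \cite{Go,MZ}.

The next statement collects some consequences of Theorem \ref{main}. Part (a) removes openness and smooth dependence from the condition of Corwin and Rothschild \cite{CR}. Parts (b) and (c) do not mention representations.

\begin{corollary}\label{consequences}
Let $N$ be graded and $D\in\bD(N)$ homogeneous.
\begin{enumerate}
\item[(a)] If $D$ is locally solvable, then $\pi(D^*)$ is injective on smooth vectors for $\mu$-almost every $\pi$.
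\item[(b)] If $D$ is locally solvable, so is its image on $N/\exp\fz'$ for almost every hyperplane $\fz'$ in the top layer $\fz$ of $\fn$.
\item[(c)] If $D=D^*$ and $L$ is a positive Rockland operator of the same degree, then $D-zL$ is locally solvable for all $z\in\bC$ outside a set of real numbers of Hausdorff dimension zero.
\end{enumerate}
\end{corollary}

The main step in the proofs is the necessity of \eqref{sublevel}. To disprove solvability one needs localised functions on $N$ which are almost annihilated by $D^*$. Localisation is usually obtained from smoothness in $\pi$, but nothing is known about the regularity of the vectors minimising $\|\pi(D^*)v\|$. In Section \ref{counting} we choose these vectors measurably, and localise by counting dimensions. They span a space of functions whose number of degrees of freedom in a ball is proportional to the volume, while the number of linear conditions needed to make such a function negligible near the boundary is essentially proportional to the area. This idea is borrowed from the theory of $L^2$-invariants of amenable groups \cite{ChG,E}, where \eqref{criterion} would correspond to the positivity of a Novikov--Shubin invariant. It is also close to Landau's density theorems \cite{La}.

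Sufficiency is proved in Section \ref{proof}. It combines an elementary uncertainty inequality, as in \cite{DS}, with the fact that $D$ commutes with right-invariant operators. Sections \ref{pairs} and \ref{applications} contain the proofs of Theorem \ref{gelfand} and of Corollary \ref{consequences}.

\section{Preliminary facts}\label{preliminary}

We refer to \cite{CG} for the representation theory of nilpotent groups and to \cite{FRz} for graded groups. Constants denoted by $C$ or $A$ may change from line to line.

\subsection{Notation}\hfill
\medskip

We fix an orthonormal basis $X_1,\dots,X_n$ of $\fn$, made of homogeneous elements if $N$ is graded. By $X^\al$ and $\tilde X^\al$ we denote the ordered monomials in the corresponding left- and right-invariant vector fields, and we set
$$
|f|_k=\sum_{|\al|\le k}\|\tilde X^\al f\|_2\ .
$$

For $r\ge1$, the volume $|B_r|$ is comparable to a fixed power of $r$ \cite{Gu}. For $r\ge2$, the exponential coordinates of $x\in B_r$ and the norm of ${\rm Ad}(x)$ are bounded by a power of $r$. Hence, on $B_r$, left-invariant derivatives up to a given order are bounded by right-invariant ones, and conversely, at the cost of a power of $r$.

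Dilations on a graded group are written $x\mapsto t\cdot x$, and $Q$ is the homogeneous dimension. We set $f^t(x)=f(t\cdot x)$ and $\pi^t(x)=\pi(t\cdot x)$. The map $\pi\mapsto\pi^t$ multiplies the Plancherel measure of a set by $t^Q$.

We also need a standard consequence of the Remez inequality. If $I$ is a fixed cube and $0<\kappa<1/g$, then, for all nonzero polynomials $p$ of degree at most $g$,
\begin{equation}\label{remez}
\int_I|p|^{-\kappa}\le C\|p\|^{-\kappa}\ ,
\end{equation}
where $\|p\|$ is the sum of the moduli of the coefficients.

\subsection{The spaces $\cH_\pi(\la)$}\hfill
\medskip

With $\hat f(\pi)=\int_Nf(x)\pi(x)^*\,dx$, we have $\widehat{Df}(\pi)=\pi(D)\hat f(\pi)$. The map $f\mapsto\hat f$ is unitary from $L^2(N)$ onto the space of $\mu$-square-integrable fields of Hilbert--Schmidt operators. If the trace norm of $\hat f$ is integrable, then $f(x)=\int\tr\big(\pi(x)\hat f(\pi)\big)\,d\mu(\pi)$.

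The operator $\pi(L)$ is essentially self-adjoint and nonnegative, and the smooth vectors of $\pi$ are those in the domains of all its powers. There is an integer $c\ge1$ such that, for $Y\in\bD(N)$ of order at most $k$ and $v$ smooth,
\begin{equation}\label{domination}
\|\pi(Y)v\|\le C_Y\big\|\big(1+\pi(L)\big)^{ck}v\big\|\ ,
\end{equation}
with $C_Y$ independent of $\pi$. See \cite{N} for the Laplacian, and \cite{HN}, \cite[Chapter 4]{FRz} for Rockland operators. In particular,
\begin{equation}\label{bernstein}
\|\pi(Y)v\|\le C_Y\la^{ck}\|v\|\ ,\qquad v\in\cH_\pi(\la)\,,\ \la\ge1\ .
\end{equation}

\begin{lemma}\label{dimension}
Each $\cH_\pi(\la)$ is finite-dimensional, and there are $C,A,\eta>0$ such that, for $\la\ge1$ and $S\subset\widehat N$ measurable,
$$
\int_S\dim\cH_\pi(\la)\,d\mu(\pi)\le C\la^A\min\{1,\mu(S)\}^\eta\ .
$$
In particular, $\mu\{\pi:\sigma_D(\pi,\la)<\infty\}\le C\la^A$.
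\end{lemma}

\begin{proof}
Rescaling a fixed bump function on $\fn$, we obtain $\psi\ge0$ with integral 1, supported in $\exp\{|Y|\le c_0\la^{-c}\}$. If $c_0$ is small, \eqref{bernstein} gives $\|\pi(\psi)v-v\|\le\frac12\|v\|$ on $\cH_\pi(\la)$. Hence, with $\ph=\psi^**\psi$,
$$
\dim\cH_\pi(\la)\le4\|\pi(\psi)\|^2_{HS}=4\tr\pi(\ph)<\infty\ .
$$
The Euclidean Fourier transform $\Phi$ of $\ph\circ\exp$ satisfies $|\Phi(\ell)|\le C\la^A(1+|\ell|)^{-n-1}$.

We use the following facts from \cite[Sections 4.2, 4.3]{CG}. The trace of $\pi(\ph)$ is the integral of $\Phi$ for the canonical measure on the coadjoint orbit of $\pi$. Integrating these measures against $\mu$ gives Lebesgue measure on $\fn^*$. Finally, there is a nonzero invariant polynomial $\Pf$ on $\fn^*$ such that each generic orbit projects bijectively onto a fixed coordinate subspace, its canonical measure being the Lebesgue measure of that subspace divided by $|\Pf|$.

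It follows that $\tr\pi(\ph)\le C\la^A|\Pf(\pi)|^{-1}$ almost everywhere, and that the integral of $\tr\pi(\ph)$ over $\widehat N$ is at most $C\la^A$. Moreover, for $t>0$,
$$
\int_{|\Pf|<t}\tr\pi(\ph)\,d\mu(\pi)\le\int_{|\Pf(\ell)|<t}|\Phi(\ell)|\,d\ell\le C\la^At^{\kappa}\ .
$$
Here we have applied \eqref{remez} to the translates of $\Pf$, which all have the same top-degree part. The integral over $S$ is therefore at most $C\la^A\big(t^\kappa+\mu(S)/t\big)$, and we take $t=\mu(S)^{1/2}$.
\end{proof}

\subsection{A priori inequalities}\hfill
\medskip

The following is a form of H\"ormander's criterion, adapted to invariant operators.

\begin{lemma}\label{apriori}
Let $D\in\bD(N)$.
\begin{enumerate}
\item[(a)] $D$ is locally solvable if and only if there are $C,s$ and a neighbourhood $U$ of $0$ such that
\begin{equation}\label{local}
\|f\|_\infty\le C\|D^*f\|_{C^s}\ ,\qquad\forall\,f\in C^\infty_c(U)\ .
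\end{equation}
\item[(b)] $D$ is polynomially solvable if and only if there is $s$ such that, for every $r\ge2$,
\begin{equation}\label{global}
\|f\|_\infty\le r^s\|D^*f\|_{C^s}\ ,\qquad\forall\,f\in C^\infty_c(B_r)\ .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, polynomial solvability is equivalent to the estimates $|f(0)|\le Cr^s\|D^*f\|_{C^s}$ on $C^\infty_c(B_r)$. Left translations turn these into \eqref{global}, with a larger $s$. This gives (b).

In the same way, \eqref{local} gives $E$ with $DE=\delta_0$ on $U$. Then $u=g*E$ solves $Du=g$ near $0$ if $g$ has small support.

Conversely, if $D$ is locally solvable, \cite[Lemma 6.1.2]{H} provides $k$ and a relatively compact neighbourhood $U'$ of $0$ such that
$$
|\lan f,g\ran|\le C\|g\|_{C^k}\|D^*f\|_{C^k}\ ,\qquad f,g\in C^\infty_c(U')\ .
$$
So, for $f$ supported in $U\Subset U'$, a fixed negative Sobolev norm of $f$ is bounded by $C\|D^*f\|_{C^k}$. We apply this to $\tilde X^\al f$ for all $\al$ up to a large order, and use the identity $D^*\tilde X^\al=\tilde X^\al D^*$. The Sobolev embedding then gives \eqref{local}.
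\end{proof}

\section{Localisation by counting dimensions}\label{counting}

In view of Section \ref{pairs}, we assume \eqref{global} for one radius only, and we allow the operator to depend on this radius.

\begin{proposition}\label{key}
Let $m,s\in\bN$, and let $\cB$ be a bounded set in the space of elements of $\bD(N)$ of order at most $m$. There are $C,A,b>0$ with the following property. If $D\in\cB$ satisfies \eqref{global} for some $r\ge2$, then
$$
\mu\big\{\pi:\sigma_D(\pi,\la)\le r^{-b}\big\}\le C\la^Ar^{-1/2}\ ,\qquad\forall\,\la\ge1\ .
$$
\end{proposition}

\begin{proof}
By Lemma \ref{dimension}, we may assume that $r$ is large and that $\la\le r$. Set
$$
p=s+c(s+m)+1\ ,\qquad b=2p\ ,\qquad k=s+m+2np\ .
$$
Let $S=\{\pi:\sigma_D(\pi,\la)\le r^{-b}\}$ and $M=\mu(S)$. Then $M$ is finite, and we may assume that $M>0$. No constant below depends on $r$, $\la$, $M$, or $D\in\cB$.

\medskip
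\noindent{\it Step 1: a space of approximate null functions.} For $\pi\in S$, choose measurably a unit vector $v_\pi\in\cH_\pi(\la)$ with $\|\pi(D^*)v_\pi\|\le r^{-b}$. Let $V$ consist of the functions
$$
f(x)=\int_S\lan\pi(x)v_\pi,w_\pi\ran\,d\mu(\pi)\ ,
$$
where $(w_\pi)$ is a square-integrable field of vectors. By the Plancherel formula, $\|f\|_2^2=\int_S\|w_\pi\|^2d\mu(\pi)$, so that $V$ is closed in $L^2(N)$.

By \eqref{bernstein} we can differentiate under the integral sign. The elements of $V$ are therefore smooth, and
\begin{equation}\label{sup}
\|Yf\|_\infty\le M^{1/2}\|f\|_2\,\sup_{\pi\in S}\|\pi(Y)v_\pi\|\ ,\qquad Y\in\bD(N)\ .
\end{equation}
The choice $w_\pi=\pi(x)v_\pi$ shows that evaluation at any point $x$ has norm exactly $M^{1/2}$ on $V$.

\medskip
\noindent{\it Step 2: a thin shell.} The set $B_r\setminus B_{r/2}$ contains $\lfloor r/10\rfloor$ disjoint shells of thickness 5, and $|B_r|\le C|B_{r/2}|$. So there is $\rho\in[r/2,r-5]$ with
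$$
|B_{\rho+5}\setminus B_\rho|\le Cr^{-1}|B_\rho|\ .
$$
Convolving the characteristic function of $B_{\rho+5/2}$ on the right with a fixed bump function, we obtain $\chi\in C^\infty_c(B_{\rho+3})$, equal to 1 on $B_{\rho+2}$ and with $\|X^\al\chi\|_\infty\le C_\al$.

Let $T=B_{\rho+3}\setminus B_{\rho+2}$ and $h=\la^{-c}r^{-1/(2n)}$, and let $Z$ be a maximal $h$-separated subset of $T$. The balls of radius $h/2$ centred on $Z$ are disjoint and contained in $B_{\rho+5}\setminus B_\rho$. Hence
$$
\#Z\le Ch^{-n}r^{-1}|B_\rho|=C\la^{cn}r^{-1/2}|B_\rho|\ .
$$

\medskip
\noindent{\it Step 3: the count.} The closed subspace
$$
W=\big\{f\in V:X^\al f(z)=0\ \text{ for }z\in Z\,,\ |\al|<k\big\}
$$
has codimension $q\le C\la^{cn}r^{-1/2}|B_\rho|$ in $V$. It is then sufficient to prove that $M|B_\rho|\le2q$.

Suppose instead that $M|B_\rho|>2q$, and let $f_1,\dots,f_q$ be an orthonormal basis of $V\ominus W$. The squared norm of evaluation at $x$, as a functional on $W$, is $M-\sum_i|f_i(x)|^2$. Its integral over $B_\rho$ is at least $M|B_\rho|-q>M|B_\rho|/2$. So there are $x_0\in B_\rho$ and $f\in W$ with $\|f\|_2=1$ and $|f(x_0)|^2\ge M/2$. Set $g=M^{-1/2}f$.

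\medskip
\noindent{\it Step 4: the contradiction.} By \eqref{sup} and \eqref{bernstein}, $\|X^\al g\|_\infty\le C_\al\la^{c|\al|}$ for all $\al$. Each $x\in T$ can be written as $z\exp Y$ with $z\in Z$ and $|Y|\le Ch$, and $g$ vanishes to order $k$ at $z$. Taylor's formula for $t\mapsto X^\al g(z\exp tY)$ gives, for $|\al|\le s+m$,
\begin{equation}\label{shell}
|X^\al g(x)|\le Ch^{k-|\al|}\la^{ck}=C\la^{c|\al|}r^{-(k-|\al|)/(2n)}\le C\la^{c(s+m)}r^{-p}\ ,\qquad x\in T\ .
\end{equation}

Next, let $u_\pi=\pi(D^*)v_\pi$. For $|\al|\le s$,
$$
\|\pi(X^\al)u_\pi\|^2\le\big\|\pi\big((X^\al)^*X^\al D^*\big)v_\pi\big\|\,\|u_\pi\|\le C\la^{c(2s+m)}r^{-2p}\ .
$$
Therefore, by \eqref{sup},
\begin{equation}\label{inside}
\|D^*g\|_{C^s}\le C\la^{c(s+m)}r^{-p}\ .
\end{equation}

We now apply \eqref{global} to $\chi g\in C^\infty_c(B_r)$. In the identity $D^*(\chi g)=\chi D^*g+[D^*,\chi]g$, the first term is controlled by \eqref{inside}. The second is supported in $T$ and is controlled by \eqref{shell}. Since $\la\le r$,
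$$
2^{-1/2}\le|(\chi g)(x_0)|\le r^s\|D^*(\chi g)\|_{C^s}\le Cr^{s+c(s+m)-p}=Cr^{-1}\ .
$$
This is impossible for $r$ large.
\end{proof}

\section{Proof of Theorems \ref{general} and \ref{main}}\label{proof}

\subsection{Necessity of \eqref{sublevel}}\hfill
\medskip

If $D$ is polynomially solvable, then \eqref{global} holds for all $r\ge2$. For $\eps\le2^{-b}$, Proposition \ref{key} with $r=\eps^{-1/b}$ gives \eqref{sublevel} with $\kappa=1/(2b)$. Larger values of $\eps$ are covered by Lemma \ref{dimension}.

\subsection{An estimate with remainder term}\hfill

\begin{lemma}\label{remainder}
Assume \eqref{sublevel}. There are $a,k,p\in\bN$ and $C_0$ such that, for $r,\la\ge1$ and $f\in C^\infty_c(B_{r+1})$,
\begin{equation}\label{conditional}
\|f\|_2\le\la^a\|D^*f\|_2+C_0r^p\la^{-1}|f|_k\ .
\end{equation}
\end{lemma}

\begin{proof}
Let $S=\{\pi:\sigma_D(\pi,\la)\le\la^{-a}\}$. By \eqref{sublevel} and Lemma \ref{dimension}, we can fix $a$ so that
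$$
\int_S\dim\cH_\pi(\la)\,d\mu(\pi)\le C\la^{-2}\ ,\qquad\forall\,\la\ge1\ .
$$
Let $m$ be the order of $D$ and $j=a+cm+1$. Denote by $\Pi$ the orthogonal projection onto $\cH_\pi(\la)$, and write $\|\ \|$ for the Plancherel norm of a field of operators. We estimate three parts of $\hat f$.

The spectral theorem and \eqref{domination} give
$$
\|(1-\Pi)\hat f\|\le\la^{-j}\|L^jf\|_2\ ,\qquad\|\pi(D^*)(1-\Pi)\hat f\|\le C\la^{cm-j}\|L^jf\|_2\ .
$$
Since the operator norm of $\hat f(\pi)$ is at most $\|f\|_1$,
$$
\|1_S\,\Pi\hat f\|\le C\la^{-1}\|f\|_1\ .
$$
Outside $S$ we use the definition of $\sigma_D$:
$$
\|1_{S^c}\,\Pi\hat f\|\le\la^a\|\pi(D^*)\Pi\hat f\|\le\la^a\|D^*f\|_2+C\la^{a+cm-j}\|L^jf\|_2\ .
$$

Altogether, $\|f\|_2\le\la^a\|D^*f\|_2+C\la^{-1}\big(\|f\|_1+\|L^jf\|_2\big)$. As $f$ is supported in $B_{r+1}$, the sum in parentheses is at most $Cr^p|f|_k$ for suitable $p,k$.
\end{proof}

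\subsection{Sufficiency of \eqref{sublevel}}\hfill
\medskip

The remainder in \eqref{conditional} contains derivatives of $f$, so it cannot be absorbed directly. We first split $f$ into pieces with controlled frequency. For this we use left convolutions, which commute with $D^*$ and barely enlarge supports.

Let $l=a(k+1)+1$. Fix a smooth function $\psi$, supported in the unit ball of $\fn$, with integral 1 and vanishing moments of orders $1,\dots,l-1$. For $0<t\le1$ set
$$
J_tf(x)=\int_\fn\psi(Y)f\big(\exp(-tY)x\big)\,dY\ .
$$
This is $\psi_t*f$, where $\psi_t(\exp Y)=t^{-n}\psi(Y/t)$. Since $\tilde X^\al(\psi_t*f)=(\tilde X^\al\psi_t)*f$, we have $|J_tf|_k\le Ct^{-k}\|f\|_2$. Taylor's formula in $t$ gives $\|J_tf-f\|_2\le Ct^l|f|_l$.

For $f\in C^\infty_c(B_r)$, define $f_0=J_1f$ and $f_i=J_{2^{-i}}f-J_{2^{1-i}}f$ for $i\ge1$. Then $f=\sum_if_i$ in $L^2(N)$, each $f_i$ is in $C^\infty_c(B_{r+1})$, and
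$$
|f_i|_k\le C_12^{ik}\|f\|_2\ ,\qquad\|D^*f_i\|_2\le C2^{-il}|D^*f|_l\ .
$$
We may assume that $C_0,C_1\ge1$. Applying \eqref{conditional} to $f_i$ with $\la=4C_0C_1r^p2^{i(k+1)}$, we obtain
$$
\|f_i\|_2\le Cr^{ap}2^{-i}|D^*f|_l+2^{-i-2}\|f\|_2\ .
$$
We sum over $i$ and absorb the term $\frac12\|f\|_2$. This gives
$$
\|f\|_2\le Cr^{ap}|D^*f|_l\ ,\qquad f\in C^\infty_c(B_r)\ .
$$

The same inequality for $\tilde X^\al f$, $|\al|\le n$, and the Sobolev embedding now yield
$$
|f(0)|\le C|f|_n\le Cr^{ap}|D^*f|_{l+n}\le Cr^s\|D^*f\|_{C^s}
$$
for some $s$. By the Hahn--Banach theorem, $D$ is polynomially solvable. Theorem \ref{general} is proved.

\subsection{Proof of Theorem \ref{main}}\hfill
\medskip

Given a neighbourhood $U$ of $0$, there is $p\in\bN$ such that
\begin{equation}\label{dilate}
B_r\subset r^p\cdot U\ ,\qquad\forall\,r\ge2\ .
\end{equation}
Let $D$ be homogeneous of degree $\gamma$ and locally solvable. For $f\in C^\infty_c(B_r)$, we apply \eqref{local} to $f^t$ with $t=r^p$. As $D^*(f^t)=t^\gamma(D^*f)^t$, we obtain \eqref{global}, with a larger $s$. So local and polynomial solvability are equivalent for homogeneous operators, and it remains to compare \eqref{criterion} with \eqref{sublevel}.

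If $L$ has degree $\nu$, then $\sigma_D(\pi^t,t^\nu\la)=t^\gamma\sigma_D(\pi,\la)$. Hence
$$
\mu\big\{\pi:\sigma_D(\pi,\la)\le\eps\big\}=\la^{Q/\nu}\mu\big\{\pi:\sigma_D(\pi,1)\le\eps\la^{-\gamma/\nu}\big\}\ ,
$$
and \eqref{sublevel} reduces to the case $\la=1$. Since $\sigma_D(\pi,1)$ is finite only on a set of finite measure, this case is equivalent to \eqref{criterion}, possibly with a smaller $\kappa$. \qed

\section{Nilpotent Gelfand pairs}\label{pairs}

\subsection{The spectrum and its Plancherel measure}\hfill
\medskip

Let $(N,K)$ be a nilpotent Gelfand pair. Then $N$ has step at most two \cite{BJR}. We write $\fn=\fv\oplus[\fn,\fn]$ with $\fv$ invariant under $K$, and use the dilations $(v,z)\mapsto(tv,t^2z)$. They commute with $K$, so that any $D\in\bD(N)^K$ is a sum $\sum_{j=0}^\gamma D^{(j)}$, with $D^{(j)}\in\bD(N)^K$ homogeneous of degree $j$. As $L$ we take a $K$-invariant sublaplacian.

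For $\xi\in\Sigma_\cD$, let $P(\xi)$, $P_j(\xi)$ and $\xi_L$ be the eigenvalues of $D$, $D^{(j)}$ and $L$ on the corresponding spherical function. Set
$$
P^\sharp=\sum_{j=0}^\gamma|P_j|\ ,\qquad\Sigma(\la)=\{\xi\in\Sigma_\cD:\xi_L\le\la\}\ .
$$

The space of each $\pi\in\widehat N$ is an orthogonal sum of finite-dimensional joint eigenspaces $V_{\pi,\tau}$ of $\bD(N)^K$, and the joint eigenvalues $\xi(\pi,\tau)$ exhaust $\Sigma_\cD$; cf. \cite{BJR} and \cite[Section 2]{FRY1}. By \eqref{bernstein}, the sets $\Sigma(\la)$ are compact. If $f$ is $K$-invariant, $\hat f(\pi)$ acts on $V_{\pi,\tau}$ as the value of the Gelfand transform of $f$ at $\xi(\pi,\tau)$. Therefore
$$
\beta(S)=\int_{\widehat N}\ \sum_{\tau\,:\,\xi(\pi,\tau)\in S}\dim V_{\pi,\tau}\ d\mu(\pi)\ .
$$
Dilations act on $\Sigma_\cD$, with $P_j(t\cdot\xi)=t^jP_j(\xi)$ and $\beta(t\cdot S)=t^Q\beta(S)$.

Now $\sigma_D(\pi,\la)$ is the minimum of $|P|$ over the points $\xi(\pi,\tau)$ that lie in $\Sigma(\la)$. Lemma \ref{dimension} then gives, for $\la\ge1$ and with constants independent of $D$,
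\begin{equation}\label{compare}
\mu\{\sigma_D(\cdot,\la)\le\eps\}\le\beta\big\{\xi\in\Sigma(\la):|P(\xi)|\le\eps\big\}\le C\la^A\mu\{\sigma_D(\cdot,\la)\le\eps\}^\eta\ .
\end{equation}

\subsection{Proof of Theorem \ref{gelfand}}\hfill
\medskip

We show that (i)--(iii) are all equivalent to
\begin{enumerate}
\item[(iv)] $\displaystyle\int_{\Sigma(1)}(P^\sharp)^{-\kappa}\,d\beta<\infty$ for some $\kappa>0$.
\end{enumerate}
By Lemma \ref{apriori}, (ii) implies (i). Since $|P|\le P^\sharp$, (iii) implies (iv).

\medskip
Assume (i). The operators $D_{[t]}=\sum_jt^{j-\gamma}D^{(j)}$, $t\ge1$, form a bounded set, and $D^*(f^t)=t^\gamma(D_{[t]}^*f)^t$. By \eqref{local} and \eqref{dilate}, there is $s$ such that, for every $r\ge2$, the operator $D_{[t]}$ with $t=r^p$ satisfies \eqref{global} on $B_r$. The Gelfand transform of $D_{[t]}$ is bounded in modulus by $P^\sharp$. So Proposition \ref{key} and \eqref{compare}, applied to $D_{[t]}$ with $\la=1$, give
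$$
\beta\big\{\xi\in\Sigma(1):P^\sharp(\xi)\le r^{-b}\big\}\le Cr^{-\eta/2}\ ,\qquad\forall\,r\ge2\ .
$$
This implies (iv).

\medskip
Assume now (iv). We may take $\kappa$ so small that $\kappa\gamma<1$. For $\la\ge1$ and $1\le t\le2$,
$$
\int_{\Sigma(\la)}|P|^{-\kappa}d\beta\le\int_{\Sigma(t^2\la)}|P|^{-\kappa}d\beta
=t^Q\la^{Q/2}\int_{\Sigma(1)}\Big|\sum_jt^j\la^{j/2}P_j(\xi)\Big|^{-\kappa}d\beta(\xi)\ .
$$
We integrate in $t$ and apply \eqref{remez} for each fixed $\xi$. The result is
$$
\int_{\Sigma(\la)}|P|^{-\kappa}d\beta\le C\la^{Q/2}\int_{\Sigma(1)}(P^\sharp)^{-\kappa}d\beta\ .
$$
This proves (iii). Together with \eqref{compare}, it also gives \eqref{sublevel}, and hence (ii).

Finally, if some $D^{(j)}$ is locally solvable, then (iv) holds for $D^{(j)}$. It then holds for $D$, because $|P_j|\le P^\sharp$. \qed

\subsection{Two examples}\hfill
\medskip

Let $N$ be the free two-step group on three generators and $K={\rm SO}_3$. With the generators suitably normalised, $\beta$ is carried by the surfaces
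$$
\xi_l(t,y)=\big((2l+1)t+y^2,\ ty,\ t^2\big)\ ,\qquad t>0\,,\ y\in\bR\,,\ l\in\bN\ ,
$$
and on each of them it is a fixed multiple of $t^3\,dt\,dy$, cf. \cite{FiRi}.

If $P\circ\xi_l=0$ for some $l$, condition (iii) fails. Otherwise the coefficients of $P\circ\xi_l$ are polynomials in $l$ without common zeros in $\bN$, so that $\|P\circ\xi_l\|$ is bounded from below. Let $g$ bound the degrees of the $P\circ\xi_l$. Rescaling $t$ by $2l+1$ and using \eqref{remez}, we find
$$
\int_{\Sigma(1)}|P|^{-\kappa}d\beta\le C\sum_l(2l+1)^{g\kappa-4}<\infty
$$
for $\kappa$ small, which gives (iv). So an ${\rm SO}_3$-invariant $D\in\bD(N)$, of any order, is locally solvable if and only if $P$ does not vanish identically on any of these surfaces.

\medskip
Let now $N=H_2$ be the five-dimensional Heisenberg group and $K={\rm U}_1\times{\rm U}_1$. Take $D=L_1-zL_2$, where $L_1,L_2$ are the two partial sublaplacians. Their eigenvalues are $|t|(2l_1+1)$ and $|t|(2l_2+1)$, and $\beta$ is a fixed multiple of $t^2dt$ for each $l\in\bN^2$. With $e_l=2l_1+1-z(2l_2+1)$, condition (iii) becomes
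$$
\sum_{l\in\bN^2}|e_l|^{-\kappa}(1+|l|)^{\kappa-3}<\infty\qquad\text{for some }\kappa>0\ .
$$
This holds if and only if $1/e_l$ grows at most polynomially, which is the Diophantine condition of \cite{MR1}. Since $D=(1+z)L_1-zL$, the example also shows that the exceptional set in Corollary \ref{consequences} (c) can be uncountable.

\section{Proof of Corollary \ref{consequences}}\label{applications}

(a) Take $\la=2^i$ and $\eps=2^{-ia}$ in \eqref{sublevel}, with $a\kappa>A$. By the Borel--Cantelli lemma, almost every $\pi$ satisfies $\sigma_D(\pi,2^i)>2^{-ia}$ for all large $i$. Fix such a $\pi$, and let $\Pi_i$ be the projection onto $\cH_\pi(2^i)$. If $v$ is smooth and $\pi(D^*)v=0$, then, for large $i$,
$$
\|\Pi_iv\|\le2^{ia}\|\pi(D^*)\Pi_iv\|=2^{ia}\|\pi(D^*)(1-\Pi_i)v\|\ .
$$
By \eqref{domination}, the last norm decays faster than any power of $2^{-i}$. Hence $v=0$.

\medskip
(b) Let $q=\dim\fz$. For $\theta$ in the unit sphere of $\fz^*$, the group $N_\theta=N/\exp(\ker\theta)$ is graded, and the image of $L$ on it is a positive Rockland operator. The function $\sigma$ of the image of $D$ is the restriction of $\sigma_D$ to $\widehat{N_\theta}\subset\widehat N$.

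For $\zeta\in\fz^*$, let $\mu_\zeta$ be the Plancherel measure of the representation induced from the character $e^{i\zeta}$ of the central subgroup $\exp\fz$. Up to constants, $\mu=\int_{\fz^*}\mu_\zeta\,d\zeta$, and the Plancherel measure of $N_\theta$ is $\mu^\theta=\int_\bR\mu_{t\theta}\,dt$. Writing \eqref{criterion} in polar coordinates, we see that
$$
\int_{\widehat{N_\theta}}\sigma_D(\pi,1)^{-\kappa}|t|^{q-1}\,d\mu^\theta(\pi)<\infty
$$
for almost every $\theta$. Fix such a $\theta$.

The central vector field of $N_\theta$ which acts as $it$ is locally solvable. By Theorem \ref{main}, there is $\kappa'>0$ such that $\mu^\theta\{\pi:\cH_\pi(1)\ne\{0\}\,,\ |t|\le t_0\}\le Ct_0^{\kappa'}$ for all $t_0>0$. Therefore
$$
\mu^\theta\{\pi:\sigma_D(\pi,1)\le\eps\}\le C\big(t_0^{\kappa'}+t_0^{1-q}\eps^\kappa\big)\ .
$$
We take $t_0=\eps^{\kappa/q}$ and apply Theorem \ref{main} on $N_\theta$ again.

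\medskip
(c) For $\pi$ nontrivial, the restriction $L_\pi$ of $\pi(L)$ to $\cH_\pi(1)$ is positive definite. Let $e(\pi)$ be its least eigenvalue. By homogeneity, $\mu\{\pi:e(\pi)\le t\}=Ct^{Q/\nu}$ for $t\le1$.

Let $D_\pi$ be the compression of $\pi(D)$ to $\cH_\pi(1)$, and $T_\pi=L_\pi^{-1/2}D_\pi L_\pi^{-1/2}$. Then $T_\pi$ is Hermitian, and the compression of $\pi(D-\bar zL)$ is $L_\pi^{1/2}(T_\pi-\bar z)L_\pi^{1/2}$. It follows that
$$
\sigma_{D-zL}(\pi,1)\ge e(\pi)\,{\rm dist}\big(z,{\rm spec}\,T_\pi\big)\ .
$$
Integrating against $\mu$ the counting measures of the eigenvalues of the $T_\pi$, we obtain a measure $\omega$ on $\bR$, which is finite by Lemma \ref{dimension}. For $t\le1$,
$$
\mu\{\pi:\sigma_{D-zL}(\pi,1)\le t^2\}\le Ct^{Q/\nu}+\omega\{y:|y-z|\le t\}\ .
$$

Suppose that $D-zL$ is not locally solvable. By Theorem \ref{main}, $z$ is real and, for every $\kappa>0$, there are arbitrarily small $t$ with $\omega\big([z-t,z+t]\big)>t^\kappa$. By the Vitali covering lemma, the set of such $z$ has finite $\kappa$-dimensional Hausdorff measure for every $\kappa>0$. So it has dimension zero. \qed

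\end{document}
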